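\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Exceptional rotations for intersections]{Exceptional rotations for intersections of plane sets of dimension greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
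Let $A$ and $B$ be Borel sets in the plane with $\mathcal H^s(A)>0$ and $\mathcal H^t(B)>0$, where $s>1$ and $t>1$. We prove that for all $g\in O(2)$ outside a set of Hausdorff dimension strictly less than one, $\dim A\cap(g(B)+z)\geq s+t-2$ for a set of translations $z$ of positive area. This confirms Mattila's intersection conjecture for plane sets of dimension greater than one. The common threshold $1$ is sharp. The best previous one, even for $A-g(B)$ to have positive area for almost all $g$, was $(\sqrt{13}-1)/2$. We also show that for $s=t$ the exceptional set can have dimension arbitrarily close to $2-s$, which answers a question of Mattila in the negative.
\end{abstract}

\maketitle

\section{Introduction}

We write $\dim$ for Hausdorff dimension, $\mathcal H^s$ for Hausdorff measure and $\mathcal L^n$ for Lebesgue measure. The orthogonal group $O(2)$ consists of two circles, so it has dimension one, and ``almost all $g$'' refers to its Haar measure. Our main result is the following.

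\begin{thm}\label{main}
For $1<s,t\leq2$ there is $c=c(s,t)>0$ with the following property. If $A,B\subset\R^2$ are Borel sets with $\mathcal H^s(A)>0$ and $\mathcal H^t(B)>0$, then there is a Borel set $E\subset O(2)$ with
$$\dim E\leq 1-c$$
such that for every $g\in O(2)\setminus E$,
\begin{equation}\label{concl}
\mathcal L^2(\{z\in\R^2:\dim A\cap(g(B)+z)\geq s+t-2\})>0.
\end{equation}
\end{thm}

In particular, if $\dim A>1$ and $\dim B>1$, then for almost all $g$ the set $A-g(B)$ has positive area, and for every $u<\dim A+\dim B-2$ the intersections have dimension at least $u$ for a set of $z$ of positive area. Mattila has conjectured this whenever $\dim A+\dim B>2$, see \cite[(1.8)]{M5}. Theorem \ref{main} fails for $s=t=1$, see Example \ref{ex1}.

The first exceptional set estimate for \eqref{concl} is Theorem 1.1 of Mattila's paper \cite{M3}. In the plane it gives $\dim E\leq4-s-t$, which has content only for $s+t>3$. In \cite{M6} he improved the bound to $3-s-t/2$, which for $s=t$ requires $s>4/3$. For almost all $g$, \eqref{concl} was also known when $s+t>2$ and $\max\{s,t\}>3/2$, by \cite{M1}. The closest earlier work is that of Pham, Shen and Tran \cite{PST}. They deduced from the Kakeya theorem of Wang and Zahl \cite{WZ} that $\dim(A-g(B))\geq\min\{\dim A+\dim B,2\}$ for almost all $g$. By a different method they proved that $A-g(B)$ has positive area for almost all $g$ when both dimensions exceed $(\sqrt{13}-1)/2=1.3027\ldots$, with an asymmetric variant and applications to intersections. Theorem \ref{main} lowers this threshold to its optimal value and gives an exceptional set estimate throughout the new range.

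Our constant $c$ is not explicit, so the bounds of \cite{M3} and \cite{M6} keep their interest where they apply. Those papers also treat $\R^n$, whereas we treat only the plane. Example \ref{ex2} shows that necessarily $c(s,t)\leq\max\{s,t\}-1$.

One of the dimensions may be at most one, provided that the set does not concentrate near lines. For $0<\gamma\leq s\leq2$, call $\mu$ an \emph{$(s,\gamma)$-measure} if
$$\mu(R)\leq r_1^{\gamma}r_2^{s-\gamma}\quad\text{for all rectangles $R$ with side lengths $r_1\leq r_2$.}$$
For instance, the square of a central Cantor set of dimension $s/2$ carries an $(s,s/2)$-measure. Let $\mathcal M(A)$ be the set of non-zero finite Borel measures with compact support in $A$.

\begin{thm}\label{general}
Let $0<\gamma\leq s,t\leq2$ and $s+t>2$. There are $c>0$ and $p>1$, depending only on $s,t,\gamma$, with the following property. Let $\mu\in\mathcal M(A)$ be an $(s,\gamma)$-measure and $\nu\in\mathcal M(B)$ a $(t,\gamma)$-measure. Then for all $g\in O(2)$ outside a Borel set of dimension at most $1-c$, the image of $\mu\times\nu$ under $(x,y)\mapsto x-g(y)$ has a density in $L^p(\R^2)$, and
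$$\dim A\cap(g(B)+z)\geq s+t-2$$
for almost all $z$ with respect to this image measure.
\end{thm}

As in \cite{PST}, we regard the pairs $(x,y)$ as lines in $\R^3$ and apply the Wang--Zahl theorem. That theorem loses a factor $\delta^{-\e}$ at scale $\delta$, so by itself it gives full dimension but not positive area. We turn the loss into a power gain for the high frequencies. In Section \ref{high} we show that without such a gain, a substantial part of the intersections $A\cap(g(B)+z)$ would be collinear at a coarser scale. In Section \ref{noncol} we show that this contradicts Bourgain's projection theorem. These two steps are the new part of the paper.

\section{Preliminaries}

Closed discs are denoted by $B(x,r)$. For a measure $\mu$ on $\R^2$, $\|\mu\|$ is its total mass and $\mu^*(r)=\sup_x\mu(B(x,r))$. Constants in $\lesssim$ and $O(\cdot)$ may depend on exponents and cut-off functions, but not on scales or measures. Fix a real radial Schwartz function $\Phi$ such that $\widehat\Phi=1$ on $B(0,1)$ and $\spt\widehat\Phi\subset B(0,2)$. Define $\phi$ by $\widehat\phi(\xi)=\widehat\Phi(\xi)-\widehat\Phi(2\xi)$, and put $\phi_\delta=\delta^{-2}\phi(\cdot/\delta)$.

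We identify $\R^2$ with $\mathbb C$ and use the coordinates of Elekes--Sharir \cite{ES} and Guth--Katz \cite{GK}. For $\tau\in\R$ let $g_\tau=(1+i\tau)/(1-i\tau)$ and
$$L_\tau(x,y)=(1-i\tau)(x-g_\tau y)=x-y+\tau v,\qquad v=-i(x+y).$$
Thus each pair $(x,y)$ defines a line $\{(L_\tau(x,y),\tau):\tau\in\R\}$ in $\R^3$. Given $\mu$ and $\nu$, we denote by $\lambda_\tau$ the image of $\mu\times\nu$ under $L_\tau$.

A $\delta$-tube is the $\delta$-neighbourhood of a unit segment in $\R^3$. We use the Wang--Zahl theorem \cite{WZ} in the form given in \cite[Theorem 1.1]{GWZ}.

\begin{thm}\label{kakeya}
For every $\e>0$ there is $\kappa>0$ such that the following holds for small $\delta$. Let $\mathbb T$ be a finite set of $\delta$-tubes such that $\sum_{T\subset W}\mathcal L^3(T)\leq\delta^{-\kappa}\mathcal L^3(W)$ for all convex sets $W$. If $\mathcal L^3(\Omega\cap T)\geq\delta^\kappa\mathcal L^3(T)$ for all $T\in\mathbb T$, then $\mathcal L^3(\Omega)\geq\delta^\e\sum_{T\in\mathbb T}\mathcal L^3(T)$.
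\end{thm}

The next lemma is a local and homogeneous version of the main estimate in \cite[Section 2]{PST}. Its proof follows theirs.

\begin{lm}\label{heavy}
For every $\e>0$ there is $\kappa>0$ with the following property. Let $0<\delta\leq\rho\leq1$, let $\mu$ and $\nu$ each be supported in a disc of radius $\rho$, and suppose that $\mu^*(r)\nu^*(r)\leq Kr^2$ for $\delta\leq r\leq\rho$. Put
$$\Omega_\tau=\{w:\lambda_\tau(B(w,\delta))>(\rho/\delta)^\e K\delta^2\}.$$
Then
$$\int_{-2}^2\lambda_\tau(\Omega_\tau)\,d\tau\lesssim(\delta/\rho)^\kappa\|\mu\|\|\nu\|.$$
\end{lm}

\begin{proof}
By translating and scaling we may assume that $\rho=1$ and that both discs are $B(0,1)$. We may also assume that $\delta$ is small. The growth condition then holds for all $r\geq\delta$. Put $m=\mu\times\nu$ and $M=\|\mu\|\|\nu\|$. It suffices to integrate over an interval $I=[\tau_0,\tau_1]$ of length $1/10$. Let $T_{x,y}$ be the $\delta$-tube along the line of $(x,y)$, centred at the middle height of $I$. Its axis covers all heights in $I$. We claim that
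\begin{equation}\label{convex}
m(\{(x,y):T_{x,y}\subset W\})\lesssim K\mathcal L^3(W)\quad\text{for convex }W.
\end{equation}
We may assume that $W$ is bounded and contains one of the tubes. Let $W_0$ and $W_1$ be its sections at heights $\tau_0$ and $\tau_1$. By convexity $\mathcal L^2(W_0+W_1)\lesssim\mathcal L^3(W)$. So $W_0+W_1$ lies in a rectangle $R$ with sides $\delta\leq r_1\leq r_2$ and $r_1r_2\lesssim\mathcal L^3(W)$. If $T_{x,y}\subset W$, then $x-y$ and $v=-i(x+y)$ lie in fixed translates of $CR$. Hence $x$ and $y$ lie in fixed discs of radius $O(r_2)$. When one of them is given, the other lies in the intersection of two perpendicular rectangles of width $O(r_1)$. The left side of \eqref{convex} is therefore at most $\mu^*(Cr_1)\nu^*(Cr_2)$, and also at most $\mu^*(Cr_2)\nu^*(Cr_1)$. The geometric mean of these bounds is $O(Kr_1r_2)$, which proves \eqref{convex}.

Take $\kappa<\e/4$ smaller than the exponent given by Theorem \ref{kakeya} for $\e/2$. Suppose that $\int_I\lambda_\tau(\Omega_\tau)\,d\tau>2\delta^\kappa M$. Let $S$ be the set of $(x,y)$ such that $L_\tau(x,y)\in\Omega_\tau$ for a set of $\tau\in I$ of length at least $\delta^\kappa$. Then $m(S)\geq\delta^\kappa M$. The set
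$$\Omega=\{(w,\tau):\tau\in I,\ \lambda_\tau(B(w,2\delta))>K\delta^{2-\e}\}$$
satisfies $\mathcal L^3(\Omega\cap T_{x,y})\gtrsim\delta^{2+\kappa}$ for $(x,y)\in S$. By Chebyshev's inequality, $\mathcal L^3(\Omega)\lesssim\delta^\e M/K$.

Choose $n=\lceil m(S)/(K\delta^2)\rceil$ points of $S$ independently according to normalized $m$. If $n>1$, then by \eqref{convex} the expected number of the corresponding tubes in a convex set $W$ is $O(\delta^{-2}\mathcal L^3(W))$. Up to constants, it is enough to test $\delta^{-O(1)}$ boxes $W$ of volume at least $\delta^2$. Chernoff's inequality thus gives a choice for which every convex $W$ contains $O(\log(1/\delta)\delta^{-2}\mathcal L^3(W))$ tubes, counted with multiplicity. This is trivial if $n=1$. There are then $\gtrsim n/\log(1/\delta)$ distinct tubes, and Theorem \ref{kakeya} gives
$$\mathcal L^3(\Omega)\gtrsim\delta^{\e/2+\kappa}M/(K\log(1/\delta)).$$
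This is a contradiction for small $\delta$.
\end{proof}

We record two consequences. First, if $\lambda_\tau''$ is the restriction of $\lambda_\tau$ to $\Omega_\tau$ and $\lambda'_\tau=\lambda_\tau-\lambda_\tau''$, then
\begin{equation}\label{split}
\big\|\lambda_\tau'*|\phi_\delta|\big\|_\infty\lesssim(\rho/\delta)^\e K,\qquad\int_{-2}^2\|\lambda''_\tau\|\,d\tau\lesssim(\delta/\rho)^\kappa\|\mu\|\|\nu\|.
\end{equation}
Second, suppose in addition that $\mu$ and $\nu$ are supported in $B(0,1)$. Let $\Pi$ be the image of $\mu\times\nu\times\mathcal L^1|_{[-1,1]}$ under $(x,y,\tau)\mapsto(L_\tau(x,y),\tau)$, and consider dyadic cubes $q$ of a fixed side length at most $\delta$. We have $\Pi(q)\leq\delta\lambda_\tau(B(w,4\delta))$ for all $(w,\tau)\in q$. So the lemma, applied with $4\delta$, gives
\begin{equation}\label{cubes}
\sum\big\{\Pi(q):\Pi(q)>C(\rho/\delta)^\e K\delta^3\big\}\lesssim(\delta/\rho)^\kappa\|\mu\|\|\nu\|.
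\end{equation}

Our other external input is Bourgain's projection theorem \cite{B}, in the robust form of He \cite[Theorem 1]{He}.

\begin{thm}\label{bourgain}
For $0<\alpha<2$ and $\kappa>0$ there is $\e>0$ such that the following holds for small dyadic $\Delta$. Let $S\subset[0,1]^2$ be $\Delta$-separated with $\#S\geq\Delta^{-\alpha+\e}$, and let $\pi$ be a probability measure on $[-2,2]$. Suppose that for all $x$, $\sigma$ and $r\geq\Delta$,
$$\#(S\cap B(x,r))\leq\Delta^{-\e}r^\kappa\#S,\qquad\pi([\sigma-r,\sigma+r])\leq\Delta^{-\e}r^\kappa.$$
Then there is $\sigma\in\spt\pi$ such that for every $S'\subset S$ with $\#S'\geq\Delta^\e\#S$, the set $\{u_1+\sigma u_2:u\in S'\}$ meets at least $\Delta^{-\alpha/2-\e}$ dyadic intervals of length $\Delta$.
\end{thm}

In the rest of this section, and in Sections \ref{high} and \ref{noncol}, $\delta=2^{-N}$ runs through a sequence tending to $0$. Measures and random variables depend on $\delta$, but exponents do not. Limits and $o(1)$ are taken along a fixed free ultrafilter, so that all bounded sequences converge. A dyadic cube has \emph{level} $a\geq0$ if its side is $2^{-\lceil aN\rceil}\approx\delta^a$. The cube of level $a$ containing a point $x$ is denoted by $x_a$.

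\begin{lm}\label{pigeon}
Let $m$ be a measure with $\|m\|\leq4$, and let $\cX^1,\dots,\cX^J$, $J\leq\sqrt N$, be measurable maps, each with at most $\delta^{-C}$ values. After removing a set of measure at most $J\delta$, the space can be partitioned into $\delta^{-o(1)}$ sets $S$ such that
$$m(S\cap\{\cX^i=u\})\leq8/\#\cX^i(S)\quad\text{for all $i$ and $u$.}$$
\end{lm}

\begin{proof}
Remove all fibres of measure less than $\delta^{C+1}$. Classify the remaining points by the integer parts of the binary logarithms of the measures of their $J$ fibres. There are $O(N)^J=\delta^{-o(1)}$ classes. The fibres of $\cX^i$ meeting a class have equal measures up to a factor $2$, and the inequality follows.
\end{proof}

A random variable is called \emph{discrete} if it has $\delta^{-O(1)}$ values. For such variables we put
$$\HH(\cX)=\lim H(\cX)/\log(1/\delta),$$
where $H$ is Shannon entropy. Conditional entropy and mutual information $\II$ are normalized in the same way, and all Shannon inequalities remain true. We write $\cX\prec\cY$ if $\HH(\cX|\cY)=0$, and $\cX\equiv\cY$ if $\cX\prec\cY\prec\cX$. Let $\pr(\cX)$ be the probability of the value taken by $\cX$, and let $\pr(\cX|\cY)=\pr(\cX,\cY)/\pr(\cY)$. We use the following elementary facts.

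\begin{itemize}
\item[(E1)] If, outside an event of probability $o(1)$, each value of $\cY$ allows at most $\delta^{-h}$ values of $\cX$, then $\HH(\cX|\cY)\leq h$. In particular, $\cX\prec\cY$ if this holds for every $h>0$.
\item[(E2)] If $\cX$ has at most $\delta^{-h}$ values, then $\PP(\pr(\cX)<\delta^{h+\e})\leq\delta^\e$. If $\pr(\cX)\leq\delta^h$ with probability $1-o(1)$, then $\HH(\cX)\geq h$.
\item[(E3)] Let $\cX'$ be a conditionally independent copy of $\cX$ given $\cY$, and let $\cY^0$ be a function of $\cY$. If $\II(\cX;\cY|\cY^0)=0$, then $\II(\cX,\cX';\cY|\cY^0)=0$.
\end{itemize}
For (E3), note that $\HH(\cX,\cX'|\cY^0)\leq2\HH(\cX|\cY^0)$ and $\HH(\cX,\cX'|\cY)=2\HH(\cX|\cY)$.

We call $\cX$ \emph{flat} if for some $n$ it has at most $n$ values, each of probability at most $\delta^{-o(1)}/n$. If $\cY$ and $(\cX,\cY)$ are flat, then by (E2), for every $\e>0$,
$$\delta^{\HH(\cX|\cY)+\e}\leq\pr(\cX|\cY)\leq\delta^{\HH(\cX|\cY)-\e}$$
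with probability $1-o(1)$. This allows us to restate Theorem \ref{bourgain} in terms of entropy.

\begin{lm}\label{entproj}
Let $\ell,\kappa>0$. Let $U=(U^1,U^2)\in[0,1]^2$ be a random point, let $\sigma\in[-2,2]$ and $\cK$ be discrete, and put $\psi=U^1+\sigma U^2$. Suppose that
\begin{equation}\label{list}
\cK,\quad(\cK,\sigma),\quad(\cK,\sigma,U_\ell),\quad(\cK,\sigma,\psi_\ell),\quad(\cK,U_j),\quad(\cK,\sigma_j)
\end{equation}
are flat for all $j\in(0,\ell]\cap\ell\mathbb Q$. Suppose also that $\II(U_\ell;\sigma|\cK)=0$, that $\HH(U_\ell|\cK)<2\ell$, and that
$$\HH(U_j|\cK)\geq\kappa j,\qquad\HH(\sigma_j|\cK)\geq\kappa j\qquad\text{for }0<j\leq\ell.$$
Then $\HH(\psi_\ell|\cK,\sigma)>\frac12\HH(U_\ell|\cK)$.
\end{lm}

\begin{proof}
Put $\Delta=2^{-\lceil\ell N\rceil}$ and $\alpha=\HH(U_\ell|\cK)/\ell\in(0,2)$. Take $\e$ from Theorem \ref{bourgain}, put $\e_1=\e/10$, and fix an integer $J\geq\kappa/\e_1$. If the conclusion fails, there is an event $\mathcal G$ of probability $1-o(1)$ on which
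\begin{gather*}
\Delta^{\alpha+\e_1}\leq\pr(U_\ell|\cK)\leq\Delta^{\alpha-\e_1},\qquad\pr(U_\ell|\cK,\sigma)\leq\Delta^{\alpha-\e_1},\\
\pr(\psi_\ell|\cK,\sigma)\geq\Delta^{\alpha/2+\e_1},\qquad\max\{\pr(U_j|\cK),\pr(\sigma_j|\cK)\}\leq\delta^{\kappa j}\Delta^{-\e_1}
\end{gather*}
for $j=\ell/J,2\ell/J,\dots,\ell$. Condition on a value of $\cK$ for which $\mathcal G$ has probability at least $1/2$. Let $S$ consist of the lower left corners of the squares $U_\ell$ that occur on $\mathcal G$. Then
$$\tfrac12\Delta^{-\alpha+\e_1}\leq\#S\leq\Delta^{-\alpha-\e_1}.$$
For the listed $j$, a square of level $j$ contains at most $\delta^{\kappa j}\Delta^{-\alpha-2\e_1}$ points of $S$. Hence $\#(S\cap B(x,r))\lesssim\Delta^{-4\e_1}r^\kappa\#S$ for $r\geq\Delta$.

The values of $\sigma$ given which $\mathcal G$ has probability at least $1/4$ have total probability at least $1/4$. Let $\pi$ be the normalized restriction of the law of $\sigma$ to these values. An interval of length $r\geq\Delta$ has $\pi$-measure $O(\Delta^{-2\e_1}r^\kappa)$. For any $\sigma\in\spt\pi$, let $S'\subset S$ correspond to the squares that occur on $\mathcal G$ together with this $\sigma$. Then $\#S'\geq\frac14\Delta^{-\alpha+\e_1}\geq\Delta^\e\#S$, but $\{u_1+\sigma u_2:u\in S'\}$ meets only $O(\Delta^{-\alpha/2-\e_1})$ dyadic intervals of length $\Delta$. This contradicts Theorem \ref{bourgain}.
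\end{proof}

\section{Proof of Theorems \ref{main} and \ref{general}}

From now on $s,t,\gamma$ are as in Theorem \ref{general}, and $\eta=s+t-2\in(0,2]$. Everything rests on the following estimate, which is proved in Sections \ref{high} and \ref{noncol}.

\begin{thm}\label{decay}
There is $c_1>0$ such that if $\mu$ is an $(s,\gamma)$-measure and $\nu$ is a $(t,\gamma)$-measure, both supported in $B(0,1)$, then
$$\int_{-1}^1\|\lambda_\tau*\phi_\delta\|_1\,d\tau\lesssim\delta^{c_1}\qquad\text{for }\delta=2^{-N},\ N=1,2,\dots.$$
\end{thm}

We first deduce an $L^p$ bound that is linear in the masses. We put $\|\lambda\|_p=\infty$ if the measure $\lambda$ has no density in $L^p$.

\begin{lm}\label{Lp}
There are $p>1$ and $c>0$ with the following property. Let $1-c<\alpha\leq1$, and let $\theta$ be a measure on $[-\frac12,\frac12]$ with $\theta([\tau-r,\tau+r])\leq r^\alpha$ for all $\tau$ and $r$. Then for $\mu$ and $\nu$ as in Theorem \ref{decay},
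$$\int\|\lambda_\tau\|_p^p\,d\theta\tau\lesssim\|\mu\|\|\nu\|.$$
\end{lm}

\begin{proof}
Put $M=\|\mu\|\|\nu\|\leq16$ and $F(w,\tau)=\lambda_\tau*\phi_\delta(w)$. We show first that for suitable $1<p\leq2$ and $c>0$,
\begin{equation}\label{Lpleb}
\int_{-1}^1\|F(\cdot,\tau)\|_p^p\,d\tau\lesssim\delta^cM.
\end{equation}
If $M\geq\delta^{c_1/2}$, then Theorem \ref{decay} and the bound $|F|\lesssim\delta^{-2}$ show that the left side is $O(\delta^{c_1/2-2(p-1)}M)$. If $M<\delta^{c_1/2}$, then
$$\mu^*(r)\nu^*(r)\lesssim\min\{r^{2+\eta},M\}\leq\delta^{2\e}r^2,\qquad\text{where }\e=\frac{c_1\eta}{4(2+\eta)}.$$
By \eqref{split} with $\rho=1$, the left side of \eqref{Lpleb} is then $O((\delta^{\e(p-1)}+\delta^{\kappa-2(p-1)})M)$. So \eqref{Lpleb} holds if $p$ is close enough to $1$.

The function $\tau\mapsto F(w,\tau)$ has spectrum in $[-4/\delta,4/\delta]$. It is therefore reproduced by convolution with $k_\delta=\delta^{-1}k(\cdot/\delta)$ for a fixed even Schwartz function $k$. By H\"older's inequality,
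$$\int\|F(\cdot,\tau)\|_p^p\,d\theta\tau\lesssim\int_\R\|F(\cdot,\tau)\|_p^p\,(\theta*|k_\delta|)(\tau)\,d\tau.$$
Here $\theta*|k_\delta|\lesssim\delta^{\alpha-1}$. For $|\tau|>1$ we have $\theta*|k_\delta|(\tau)\lesssim\delta^{10}\tau^{-2}$ and $\|F(\cdot,\tau)\|_p^p\lesssim\delta^{-2}M$. Thus the integral is $O(\delta^{c+\alpha-1}M+\delta^8M)$. Finally,
$$\|\lambda_\tau\|_p\leq\|\lambda_\tau*\Phi\|_p+\sum_{N\geq1}\|\lambda_\tau*\phi_{2^{-N}}\|_p,$$
and $\|\lambda_\tau*\Phi\|_p^p\lesssim M$. Minkowski's inequality in $L^p(\theta)$ completes the proof.
\end{proof}

The passage from such a bound to the dimension of the intersections, by rescaling, follows the idea of \cite{M4} and \cite{M6}.

\begin{proof}[Proof of Theorem \ref{general}]
After a dilation and multiplication by constants, we may assume that $\mu$ and $\nu$ are supported in $B(0,1)$. The group $O(2)$ is covered by finitely many arcs $\{g_\tau g_0:|\tau|\leq1/2\}$. Replacing $\nu$ by its image under $g_0$, we need only consider $g=g_\tau$ with $|\tau|\leq1/2$.

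For dyadic squares $Q,Q'$ of side $r=2^{-k}$, $k\geq0$, let $\lambda_\tau^{Q,Q'}$ be the image of $\mu|_Q\times\nu|_{Q'}$ under $L_\tau$. Blowing $Q$ up to unit size and multiplying by $r^{-s}$ turns $\mu|_Q$ into an $(s,\gamma)$-measure of mass $r^{-s}\mu(Q)$, and similarly for $\nu|_{Q'}$. So for $\theta$ as in Lemma \ref{Lp},
$$\int\|\lambda_\tau^{Q,Q'}\|_p^p\,d\theta\tau\lesssim r^{\eta p+2}\,r^{-s-t}\mu(Q)\nu(Q')=r^{\eta(p-1)}\mu(Q)\nu(Q').$$
It follows that
$$\Sigma(\tau)=\sum_{k\geq0}(k+1)^{-2}2^{k\eta(p-1)}\sum_{Q,Q'}\|\lambda_\tau^{Q,Q'}\|_p^p$$
is $\theta$-integrable, where the inner sum is over squares of side $2^{-k}$. The function $\Sigma$ is lower semicontinuous, so $\{\Sigma=\infty\}$ is a Borel set. By Frostman's lemma \cite[Theorem 8.8]{M2} its dimension is at most $1-c$.

Suppose that $\Sigma(\tau)<\infty$. Then $\lambda_\tau\in L^p$. Disintegrate $\mu\times\nu=\int m_w\,d\lambda_\tau w$ into probability measures $m_w$ on $L_\tau^{-1}\{w\}\cap(\spt\mu\times\spt\nu)$. For $\lambda_\tau$ almost all $w$ we have $m_w(Q\times Q')=\lambda^{Q,Q'}_\tau(w)/\lambda_\tau(w)$, and hence
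$$\sum_{Q,Q'}m_w(Q\times Q')^p\leq C(w)(k+1)^22^{-k\eta(p-1)}\qquad\text{for all }k.$$
Let $u<\eta$. The cubes $Q\times Q'$ of side $2^{-k}$ with $m_w(Q\times Q')>2^{-ku}$ have total measure at most $C(w)(k+1)^22^{-k(\eta-u)(p-1)}$, which is summable in $k$. The Borel--Cantelli lemma and the mass distribution principle give $\dim\spt m_w\geq u$. On $L_\tau^{-1}\{w\}$ the map $(x,y)\mapsto x$ is a similarity, and it takes $\spt m_w$ into $A\cap(g_\tau(B)+z)$ with $z=w/(1-i\tau)$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Frostman's lemma gives $\mu\in\mathcal M(A)$ with $\mu^*(r)\leq r^s$. A rectangle with sides $r_1\leq r_2$ is covered by $2r_2/r_1$ discs of radius $r_1$, so $\mu/2$ is an $(s,s-1)$-measure. The same argument applies to $B$. Now use Theorem \ref{general} with $\gamma=\min\{s,t\}-1$.
\end{proof}

\section{High frequencies and collinear intersections}\label{high}

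We begin the proof of Theorem \ref{decay}. If it fails, there is a sequence $\delta=2^{-N}\to0$ with measures $\mu$ and $\nu$ such that
\begin{equation}\label{nogain}
\int_{-1}^1\|\lambda_\tau*\phi_\delta\|_1\,d\tau\geq\delta^{o(1)}.
\end{equation}
Apply Lemma \ref{pigeon} to $\mu$ and to $\nu$, with the maps $x\mapsto x_{j/J}$, $1\leq j\leq J=\lfloor\sqrt N\rfloor$. By the triangle inequality, \eqref{nogain} persists for one pair of pieces, and both of these must have mass at least $\delta^{o(1)}$. We replace $\mu$ and $\nu$ by these pieces, normalized to be probability measures. Then \eqref{nogain} still holds,
\begin{equation}\label{frost}
\mu^*(r)\leq\delta^{-o(1)}r^s,\qquad\nu^*(r)\leq\delta^{-o(1)}r^t,
\end{equation}
and both measures give mass at most $\delta^{-o(1)}r^\gamma$ to every strip of width $r$.

Let $n(a)$ be the number of squares of level $a$ meeting the piece chosen for $\mu$. Since $n(a)\leq n(a')\lesssim\delta^{-2(a'-a)}n(a)$ for $a\leq a'$, the functions $\log n(a)/\log(1/\delta)$ converge uniformly on $[0,1]$ to a non-decreasing $2$-Lipschitz function $f_\mu$ with $f_\mu(0)=0$. Thus, uniformly in $a\in[0,1]$,
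\begin{equation}\label{branch}
n(a)=\delta^{-f_\mu(a)+o(1)},\qquad\mu^*(\delta^a)\leq\delta^{f_\mu(a)-o(1)}.
\end{equation}
By \eqref{frost}, $f_\mu(a)\geq sa$. Define $f_\nu$ in the same way, and put
$$f(a)=f_\mu(a)+f_\nu(a)-2a.$$
Then $f$ is $2$-Lipschitz, $f(0)=0$ and $f(a)\geq\eta a$.

Call $a\in[0,1]$ \emph{good} if $f(a')\geq f(a)$ for all $a'\in[a,1]$. In particular $0$ is good. If $a$ is good and $Q,Q'$ are squares of level $a$, then by \eqref{branch} the hypothesis of Lemma \ref{heavy} holds for $\mu|_Q$ and $\nu|_{Q'}$ with
\begin{equation}\label{Kgood}
\rho=\delta^a,\qquad K=\delta^{f(a)-o(1)}.
\end{equation}
For $0<j\leq1$, a minimum point $a$ of $f$ on $[\eta j/2,1]$ is good, and $\eta a\leq f(a)\leq\eta j$. Therefore
\begin{equation}\label{good1}
\text{for $0<j\leq1$ there is a good point in $[\eta j/2,j]$.}
\end{equation}

Fix a good point $a_*\in(0,1/3]$. Let $b$ be a minimum point of $f(a)-\eta a/2$ on $[\eta a_*/8,1]$. Then $\eta b/2\leq f(\eta a_*/8)\leq\eta a_*/4$, so $2b\leq a_*$. Moreover,
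\begin{equation}\label{gain}
f(b+j)-f(b)\geq\eta j/2\qquad\text{for }0\leq j\leq1-b,
\end{equation}
and so $b$ is good. Minimizing $f$ on $[b+\eta j/4,1]$ and using \eqref{gain}, we see that
\begin{equation}\label{good2}
\text{for $0<j\leq b$ there is a good point in $[b+\eta j/4,b+j]$.}
\end{equation}
Fix a good point $d=b+\ell$ with $0<\ell\leq b$. By \eqref{gain}, one of the functions $f_\mu$ and $f_\nu$ increases by more than $\ell$ on $[b,d]$. Since $L_{-\tau}(y,x)=-L_\tau(x,y)$, we may interchange $\mu$ and $\nu$, and so assume that
\begin{equation}\label{wlog}
f_\nu(d)-f_\nu(b)>\ell.
\end{equation}

Let $(X,Y,\tau)$ have the law $\PP_0=\mu\times\nu\times\frac12\mathcal L^1|_{[-1,1]}$, and put
$$P=(L_\tau(X,Y),\tau),\qquad P_*=P_{a_*}.$$
We think of $P$ as a rigid motion taking $Y$ to $X$. The next lemma says that, with substantial probability, $X$ lies near a line that depends only on this motion.

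\begin{lm}\label{collinear}
One can assign to each cube $q\subset\R^3$ of level $a_*$ a line $\Lambda(q)\subset\R^2$ in such a way that
\begin{equation}\label{col}
\PP_0\big(\dist(X,\Lambda(P_*))\leq C\delta^{a_*}\big)\geq\delta^{o(1)}.
\end{equation}
\end{lm}

\begin{proof}
Let $\rho=2^{-\lceil a_*N\rceil}$ and $m=\mu\times\nu$. Let $D$ run through the cubes of level $a_*$ in $\R^4$ with $m(D)>0$. There are at most $\delta^{-f(a_*)-o(1)}\rho^{-2}$ of them. Choose a point $(x_D,y_D)\in D\cap\spt m$, put $v_D=-i(x_D+y_D)$, and define
$$F_D(w,\tau)=\int_D\phi_\delta(w-L_\tau(x,y))\,dm(x,y).$$
Let $u$ be the sign of $\sum_DF_D$ on $[-4,4]^2\times[-1,1]$ and zero elsewhere. Let $u_q$ be its restriction to the cube $q$ of level $a_*$. By \eqref{nogain} and the rapid decay of $\phi$,
$$\sum_{D,q}\int u_qF_D\geq\delta^{o(1)}.$$

Write frequencies as $(\xi,\xi_3)\in\R^2\times\R$. On the Fourier support of $F_D$ we have $1/2\leq\delta|\xi|\leq2$ and $|\xi_3+\xi\cdot v_D|\leq6\rho/\delta$. Hence $F_D=F_D*k_D$, where
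$$\widehat{k_D}(\xi,\xi_3)=\chi_1(\delta\xi)\,\chi_2(\delta(\xi_3+\xi\cdot v_D)/\rho).$$
Here $\chi_1$ and $\chi_2$ are fixed even smooth functions with compact support and values in $[0,1]$, $\chi_1=1$ on $\spt\widehat\phi$, $0\notin\spt\chi_1$, and $\chi_2=1$ on $[-6,6]$. The kernel $k_D$ is even, $\|k_D\|_1\lesssim1$, and $k_D$ decays rapidly outside a ball of radius $\delta/\rho\lesssim\delta^{1/3}\rho$.

Write $D\sim q$ if $q\subset[-4,4]^2\times[-1,1]$ and the line of $(x_D,y_D)$ passes within $C\rho$ of $q$. Each $D$ is related to $O(1/\rho)$ cubes $q$. By rapid decay, the unrelated pairs contribute $O(\delta)$, and so do the tails of $u_q*k_D$ outside $3q$. Therefore
\begin{equation}\label{pairs}
\sum_{D\sim q}\int_{3q}|u_q*k_D|\,|F_D|\geq\delta^{o(1)}.
\end{equation}

Fix $\e>0$. By \eqref{split} and \eqref{Kgood}, $|F_D|\leq F_D'+F_D''$ with non-negative functions satisfying
$$F_D'\leq\delta^{f(a_*)-\e-o(1)},\qquad\int_{|\tau|\leq2}F_D''\lesssim\delta^{\kappa/2}m(D).$$
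Since $|u_q*k_D|\lesssim1$ and the cubes $3q$ have bounded overlap, the functions $F''_D$ contribute $O(\delta^{\kappa/2})$ to \eqref{pairs}. Call a pair $D\sim q$ \emph{resonant} if
$$\|u_q*k_D\|_2^2\geq\delta^{4\e}\rho^3.$$
For any other pair, the Cauchy--Schwarz inequality shows that the contribution of $F_D'$ is at most $\delta^{f(a_*)+\e-o(1)}\rho^3$. There are at most $\delta^{-f(a_*)-o(1)}\rho^{-3}$ pairs, so these contributions add up to at most $\delta^{\e-o(1)}$. A resonant pair contributes $O(\rho\,m(D))$. We conclude that
\begin{equation}\label{res}
\sum_{(D,q)\text{ resonant}}\rho\,m(D)\geq\delta^{o(1)}.
\end{equation}

Now fix $q$. By Plancherel's theorem $\int|\widehat{u_q}|^2\leq\rho^3$, while the integral over $\spt\widehat{k_D}$ is at least $\delta^{4\e}\rho^3$ for each $D$ resonant with $q$. By averaging, some frequency $(\xi,\xi_3)$ belongs to $\spt\widehat{k_D}$ for at least a fraction $\delta^{4\e}$ of these $D$, weighted by $m(D)$. For such $D$, the point $v_D$ is within $O(\rho)$ of the line $\{v:\xi_3+\xi\cdot v=0\}$.

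Let $(w_q,\tau_q)$ be the centre of $q$ and $I_q$ its projection to the $\tau$-axis. If $(x,y)\in D\sim q$ and $\tau\in I_q$, then
$$2x=L_\tau(x,y)+(i-\tau)v=w_q+(i-\tau_q)v_D+O(\rho).$$
So for the selected $D$, the point $x$ lies within $O(\rho)$ of a line depending only on $q$. Also, on $D\times I_q$ we have $P_*=q+\rho n$ for one of $O(1)$ vectors $n\in\Z^2\times\{0\}$. We fix the most popular $n$ and assign the line just found to $q+\rho n$. By \eqref{res}, the probability in \eqref{col} is then at least $\delta^{4\e+o(1)}$. The constant $C$ does not depend on $\e$. Hence an assignment that maximizes this probability, up to a factor $2$, satisfies \eqref{col}.
\end{proof}

\section{The intersections are not collinear}\label{noncol}

We complete the proof of Theorem \ref{decay} by deriving a contradiction from \eqref{col}. Let $\PP$ be $\PP_0$ conditioned on an event $\mathcal E$ that is contained in the event of \eqref{col} and has $\PP_0(\mathcal E)\geq\delta^{o(1)}$. Thus $\PP\leq\delta^{-o(1)}\PP_0$, and all entropies refer to $\PP$. The lemmas below hold for every such $\mathcal E$. A particular one will be chosen at the end.

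Put $T=(X,Y)$, $G=g_\tau$ and $Z=X-GY$, so that $P$ is a bi-Lipschitz image of $(Z,G)$. Write
$$\Lambda=\Lambda(P_*)=\{x:x\cdot ie^{i\varphi}=\beta\},\qquad0\leq\varphi<\pi,\quad|\beta|\leq2,$$
and let $\Lambda_a$ be the square of level $a$ containing $(\beta,\varphi)$. By \eqref{branch}, (E1) and (E2),
\begin{equation}\label{prod}
\HH(X_{a_1},Y_{a_2},\tau_{a_3})=f_\mu(a_1)+f_\nu(a_2)+a_3\qquad\text{for }a_1,a_2,a_3\in[0,1].
\end{equation}

\begin{lm}\label{full}
If $a$ is good and $a\leq a'\leq1$, then $\HH(T_a,P_{a'})=f(a)+3a'$. Consequently
\begin{equation}\label{indep}
\HH(P_{a'})=3a',\qquad\HH(T_a|P_{a'})=f(a),\qquad\II(T_a;P_{a'}|P_a)=0.
\end{equation}
\end{lm}

\begin{proof}
We have $(T_a,P_a)\equiv(T_a,\tau_a)$, which has entropy $f(a)+3a$ by \eqref{prod}. This proves the case $a'=a$, and the upper bound in general. If $a'>a$, apply \eqref{cubes} at scale $\delta^{a'}$ to each pair of squares of level $a$, using \eqref{Kgood}. For every $\e>0$ the exceptional event has $\PP_0$-probability at most a positive power of $\delta$. Hence
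\begin{equation}\label{pointwise}
\pr(T_a,P_{a'})\leq\delta^{f(a)+3a'-\e}\quad\text{with $\PP$-probability }1-o(1),
\end{equation}
and (E2) gives the lower bound. The first formula in \eqref{indep} is the case $a=0$, and the others follow from it.
\end{proof}

Let $(T',\tau')$ be a conditionally independent copy of $(T,\tau)$ given $P_*$. Primes will denote the variables formed from this copy.

\begin{lm}\label{line}
For every $\e>0$,
\begin{equation}\label{sep}
\PP(|X-X'|\leq\delta^\e)=o(1).
\end{equation}
Moreover, $\Lambda_a\prec P_a$ for every good $a\in(0,a_*]$.
\end{lm}

\begin{proof}
Take a good $a$ with $0<a<\min\{\e,a_*\}$. By \eqref{pointwise} and (E2), $\pr(T_a|P_*)\leq\delta^{\eta a/2}$ with probability $1-o(1)$. So with probability $1-o(1)$ the cube $T_a'$ is neither $T_a$ nor one of its neighbours. Since $|Y-Y'|=|X-X'|+O(\delta^{a_*})$, this gives \eqref{sep}.

Now let $a\in(0,a_*]$ be good. Both $X$ and $X'$ are within $O(\delta^a)$ of $\Lambda$. So $\Lambda_a\prec(T_a,T_a')$, by \eqref{sep} and (E1). Also $\Lambda_a$ is a function of $P_*$. Therefore
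$$\HH(\Lambda_a|P_a)\leq\II(T_a,T_a';P_*|P_a)=0,$$
by \eqref{indep} and (E3).
\end{proof}

The next lemma is the only place where the bound for strips is used.

\begin{lm}\label{spread}
Let $\e>0$, and let $e$ be a Borel map from $\R^2$ to the lines through the origin, possibly depending on $\delta$. Then
$$\PP\big(\angle(\Lambda,e(X))\leq\delta^\e\big)=o(1),\qquad\PP\big(\angle(G^{-1}\Lambda,e(Y))\leq\delta^\e\big)=o(1).$$
\end{lm}

\begin{proof}
We may assume that $\e<a_*$. Fix a maximal $\delta^\e$-separated set of lines meeting $B(0,2)$, and let $\chi(x)$ be a member nearest to the line $x+e(x)$. Each level set of $\chi$ in $B(0,1)$ lies in a strip of width $O(\delta^\e)$. So by \eqref{frost}, the restriction $\mu_0$ of $\mu$ to a level set satisfies
$$\mu_0^*(r)\nu^*(r)\leq\delta^{-o(1)}\min\{r^{2+\eta},\delta^{\gamma\e}\}\leq\delta^{\e'-o(1)}r^2,\qquad\e'=\frac{\gamma\e\eta}{2+\eta}.$$
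Apply \eqref{cubes} at scale $\delta^{a_*}$, with $\rho=1$, to $\mu_0$ and $\nu$, and sum over the level sets. We obtain $\pr(\chi(X),P_*)\leq\delta^{3a_*+\e'/2}$ with probability $1-o(1)$.

On the first event of the lemma, $\chi(X)$ is within $O(\delta^\e)$ of $\Lambda(P_*)$. So the pair $(\chi(X),P_*)$ takes only $O(\delta^{-3a_*})$ values there, and the event has probability $o(1)+O(\delta^{\e'/2})$. The second event is treated in the same way, with the line $G^{-1}(\Lambda-Z)$. This line passes within $O(\delta^{a_*})$ of $Y$, and $P_*$ determines it up to an error $O(\delta^{a_*})$.
\end{proof}

We now study the levels between $b$ and $d=b+\ell\leq2b\leq a_*$. Put
$$\cC=(P_b,\Lambda_b),\qquad\cD=(\cC,T_b).$$
By Lemma \ref{line}, $\cC\equiv P_b$ and $\cD\equiv(T_b,\tau_b)$. So \eqref{prod} gives, for $b\leq a\leq d$,
\begin{equation}\label{condprod}
\begin{gathered}
\HH(X_a|\cD)=f_\mu(a)-f_\mu(b),\qquad\HH(Y_a|\cD)=f_\nu(a)-f_\nu(b),\\
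\II(X_a;Y_a|\cD)=0,\qquad\II(T_a;\tau_a|\cD)=0.
\end{gathered}
\end{equation}

Let $(\beta_\circ,\varphi_\circ)$ be the lower left corner of $\Lambda_b$, and let $G_\circ$ be the rotation corresponding to the left end point of $\tau_b$. These are functions of $\cC$. Define real coordinates, indexed by superscripts, by
$$X=e^{i\varphi_\circ}(X^1+iX^2),\qquad G_\circ Y=e^{i\varphi_\circ}(Y^1+iY^2),\qquad Z=e^{i\varphi_\circ}(Z^1+iZ^2),$$
and write $G=e^{i\vartheta}G_\circ$ with $\vartheta=O(\delta^b)$. Let $\sigma$ be the left end point of the interval $X^1_b$, and put
\begin{gather*}
U=\delta^{-b}(\beta-\beta_\circ,\varphi-\varphi_\circ)\in[0,1]^2,\qquad\psi=U^1+\sigma U^2,\\
\zeta=X^1-Y^1,\qquad\omega=X^2-Y^2,\qquad\cK=(\cC,\zeta_d).
\end{gather*}
Since $X$ is within $O(\delta^{2b})$ of $\Lambda$, we have $X^2=\beta+(\varphi-\varphi_\circ)X^1+O(\delta^{2b})$, that is,
\begin{equation}\label{online}
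X^2=\beta_\circ+\delta^b\psi+O(\delta^{2b}).
\end{equation}
Expanding $Z=X-GY$ gives $\zeta=Z^1-\vartheta Y^2+O(\delta^{2b})$ and $\omega=Z^2+\vartheta Y^1+O(\delta^{2b})$. Since $Y^2=\beta_\circ-Z^2+O(\delta^b)$, we obtain
\begin{equation}\label{linear}
\zeta=Z^1+\vartheta(Z^2-\beta_\circ)+O(\delta^{2b}),\qquad\omega=Z^2+\vartheta Y^1+O(\delta^{2b}).
\end{equation}

These formulas have the following consequences for $a=b+j$, $0\leq j\leq\ell$.
\begin{itemize}
\item[(i)] $(\cC,P_a)\equiv(\cC,\zeta_a,Z^2_a,\tau_a)$ and $(\cD,P_a)\equiv(\cD,\zeta_a,\omega_a,\tau_a)$. Also $\HH(\zeta_a|\cC)\leq j$ and $\HH(\omega_a|\cD)\leq j$. In particular $P_b\prec\cK\prec P_d$.
\item[(ii)] $(\cC,X^2_a)\equiv(\cC,\psi_j)$ and $(\cC,U_j)\equiv(\cC,\Lambda_a)$.
\item[(iii)] $(\cC,\sigma_{a'})\equiv(\cC,T_{a'})$ for $a'\leq b$, since $X^2=\beta_\circ+O(\delta^b)$ and $Y=G^{-1}(X-Z)$. In particular $(\cC,\sigma)\equiv\cD$.
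\end{itemize}
If $a$ is good, then (ii), (iii) and Lemma \ref{line} give
\begin{equation}\label{det1}
X_a^2\prec(\cD,U_j)\prec(\cD,P_a)\equiv(\cD,\zeta_a,\omega_a,\tau_a).
\end{equation}
The variable $\tau_a$ can be dropped here. Indeed, $X^2_a$, $\zeta_a$ and $\omega_a$ are determined by $(\cD,T_a)$, so
$$\HH(X_a^2|\cD,\zeta_a,\omega_a)=\II(X^2_a;\tau_a|\cD,\zeta_a,\omega_a)\leq\II(T_a;\tau_a|\cD)=0.$$
Thus
\begin{equation}\label{det2}
X_a^2\prec(\cD,\zeta_a,\omega_a)\qquad\text{for good }a\in(b,d].
\end{equation}

Define
$$h=\HH(\psi_\ell|\cK,\sigma)=\HH(X^2_d|\cD,\zeta_d).$$
We shall verify the hypotheses of Lemma \ref{entproj} and show that, contrary to its conclusion, $\HH(U_\ell|\cK)=2h$.

\begin{lm}\label{bounds}
We have $h<\ell$, and for $0<j\leq\ell$,
$$\HH(U_j|\cK)\geq\eta^2j/16,\qquad\HH(\sigma_j|\cK)\geq\eta^2j/2.$$
\end{lm}

\begin{proof}
Given $\cD$ and $X_d$, the pair $(\zeta_d,\omega_d)$ determines $Y_d$. So by (i), \eqref{det2} and \eqref{condprod},
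\begin{align*}
2\ell\geq\HH(\zeta_d,\omega_d|\cD)&=\HH(X^2_d|\cD)+\HH(\zeta_d,\omega_d|\cD,X^2_d)\\
&\geq h+\HH(Y_d|\cD,X_d)=h+f_\nu(d)-f_\nu(b).
\end{align*}
Hence $h<\ell$ by \eqref{wlog}.

For good $a\leq b$, (iii) and \eqref{indep} give $\HH(\sigma_a|\cK)\geq\HH(T_a|P_*)=f(a)\geq\eta a$. The bound for $\sigma_j$ now follows from \eqref{good1}.

For $U_j$, suppose first that $a=b+j\in(b,d]$ is good. We claim that
\begin{equation}\label{half}
\HH(X^2_a|\cD)\geq\tfrac12(f_\mu(a)-f_\mu(b)),\qquad\HH(Y^1_a|\cD)\geq\tfrac12(f_\nu(a)-f_\nu(b)).
\end{equation}
Take a copy of the whole sample that is conditionally independent given $X_a$, and mark its variables with a tilde. By \eqref{condprod}, $\II(\cD;X_a|X_b)=0$. So (E3) gives
$$\HH(X_a|\cD,\tilde\cD)=f_\mu(a)-f_\mu(b).$$
Let $0<\e<b$. Apply Lemma \ref{spread} with $e(X)$ a function of $X_a$ chosen to maximize the conditional probability of the first event there. It follows that $\angle(\Lambda,\tilde\Lambda)>\delta^\e$ with probability $1-o(1)$. So $X^2$ and $\tilde X^2$ are, up to $O(\delta^a)$, coordinates of $X$ in two known directions making an angle $\gtrsim\delta^\e$. Since $\e$ is arbitrary, $X_a\prec(\cD,\tilde\cD,X^2_a,\tilde X^2_a)$. Hence $f_\mu(a)-f_\mu(b)\leq2\HH(X^2_a|\cD)$. The second inequality in \eqref{half} is proved in the same way, because $Y^1$ is the coordinate of $Y$ in a direction within $O(\delta^b)$ of that of $G^{-1}\Lambda$.

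By Lemma \ref{full}, $\HH(P_d|\cD,P_a)=3(d-a)$. The variables $Z^2_d$ and $\tau_d$ account for at most $2(d-a)$ of this, so $\HH(\zeta_d|\cD,P_a)\geq d-a$ by (i). Using also \eqref{det1} and \eqref{condprod}, we get
\begin{align*}
\HH(\zeta_d|\cD,X_a^2)&=\HH(\zeta_a|\cD,X^2_a)+\HH(\zeta_d|\cD,X^2_a,\zeta_a)\\
&\geq\HH(\zeta_a|\cD,X_a)+\HH(\zeta_d|\cD,P_a)\geq\HH(Y^1_a|\cD)+d-a.
\end{align*}
Since $\HH(\zeta_d|\cD)\leq\ell$, it follows from \eqref{det1}, \eqref{half} and \eqref{gain} that
\begin{align*}
\HH(U_j|\cK)&\geq\HH(X^2_a|\cD,\zeta_d)=\HH(X^2_a|\cD)+\HH(\zeta_d|\cD,X^2_a)-\HH(\zeta_d|\cD)\\
&\geq\HH(X^2_a|\cD)+\HH(Y^1_a|\cD)-j\geq\tfrac12(f(a)-f(b))\geq\eta j/4.
\end{align*}
For general $j$, apply \eqref{good2}.
\end{proof}

\begin{lm}\label{double}
We have $\II(U_\ell;\sigma|\cK)=0$ and $\HH(U_\ell|\cK)=2h$.
\end{lm}

\begin{proof}
We return to the copy $(T',\tau')$. The variables $\cC$ and $U$ are functions of $P_*$, so they are common to the two copies. By \eqref{linear}, $\zeta'=\zeta+O(\delta^{2b})$, so $\cK'\equiv\cK$. We have $P_b\prec\cK\prec P_*$. Hence \eqref{indep} and the conditional independence of the copies give
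\begin{equation}\label{twoind}
\II(T_b;P_*|\cK)=0,\qquad\II(T_b';P_*,T_b|\cK)=0.
\end{equation}
The first of these implies $\II(U_\ell;\sigma|\cK)=0$. Put $\cF=(\cK,T_b,T_b')$. By \eqref{twoind} and the symmetry between the copies,
\begin{gather*}
\HH(U_\ell|\cF)=\HH(U_\ell|\cK),\qquad\HH(\psi_\ell|\cF)=\HH(\psi'_\ell|\cF)=h,\\
\HH(P_d|\cF)=\HH(P_d|\cK)\geq\HH(P_d|P_b)-\ell=2\ell.
\end{gather*}

By \eqref{online}, $|X-X'|\leq|\sigma-\sigma'|+O(\delta^b)$. So \eqref{sep} shows that for every $\e>0$, $|\sigma-\sigma'|\geq\delta^\e$ with probability $1-o(1)$. From \eqref{linear}, and since $Y^1=\sigma-\zeta+O(\delta^b)$, we have
$$\omega-\omega'=\vartheta(\sigma-\sigma')+O(\delta^{2b}),\qquad\psi-\psi'=U^2(\sigma-\sigma').$$
The first identity, together with (i), shows that $P_d\prec(\cF,\omega_d,\omega_d')$. Thus $\HH(\omega_d,\omega_d'|\cF)\geq2\ell$. Each of the two variables has entropy at most $\ell$ given $\cF$, so
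$$\II(\omega_d;\omega_d'|\cF)=0.$$
By \eqref{det2} and (ii), $\psi_\ell\prec(\cF,\omega_d)$ and $\psi_\ell'\prec(\cF,\omega'_d)$. Therefore $\HH(\psi_\ell,\psi'_\ell|\cF)=2h$. The second identity shows that $(\cF,U_\ell)\equiv(\cF,\psi_\ell,\psi'_\ell)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Suppose that the theorem fails, so that \eqref{col} holds. The variables $U$, $\sigma$ and $\cK$ were defined without reference to $\mathcal E$. Enumerate the countably many variables in \eqref{list}. They have at most $\delta^{-C}$ values, with a common $C$. Apply Lemma \ref{pigeon} to the first $\lfloor\sqrt N\rfloor$ of them and to the restriction of $\PP_0$ to the event in \eqref{col}. Let $\mathcal E$ be a class of largest measure. Then $\PP_0(\mathcal E)\geq\delta^{o(1)}$, and all the variables in \eqref{list} are flat for $\PP$.

By Lemmas \ref{bounds} and \ref{double}, the other hypotheses of Lemma \ref{entproj} hold with $\kappa=\eta^2/16$. That lemma gives
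$$h=\HH(\psi_\ell|\cK,\sigma)>\tfrac12\HH(U_\ell|\cK)=h,$$
which is absurd.
\end{proof}

\section{Examples}

We first check that the threshold in Theorem \ref{main} cannot be lowered.

\begin{ex}\label{ex1}
There are compact sets $A,B\subset\R^2$ of positive $\mathcal H^1$ measure such that $\mathcal L^2(A-g(B))=0$ for almost all $g\in O(2)$.
\end{ex}

\begin{proof}
Let $A$ be the four-corner Cantor set and $B$ a line segment. By Besicovitch's projection theorem \cite[Theorem 18.1]{M2}, almost all orthogonal projections of $A$ have length zero. The projection of $A-g(B)$ along the direction of $g(B)$ is a translate of the projection of $A$.
\end{proof}

The second example is a variant of the lattice construction of Kaufman and Mattila \cite{KM}.

\begin{ex}\label{ex2}
For $1<s<2$ there is a compact set $A\subset\R^2$ with $\dim A\geq s$ and
$$\dim\{g\in O(2):\mathcal L^2(A-g(A))=0\}\geq2-s.$$
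\end{ex}

\begin{proof}
We use the following standard bound \cite[Example 4.6]{F}. If in a Cantor construction each interval of generation $k-1$ contains at least $m_k\geq2$ intervals of generation $k$, with gaps at least $\e_k\downarrow0$, then the limit set has dimension at least
$$\liminf_{k\to\infty}\frac{\log(m_1\cdots m_{k-1})}{-\log(m_k\e_k)}.$$
Let $q_k$ be a very rapidly increasing sequence of integers, and put $\delta_k=q_k^{-2/s}$ and $n_k=(kq_k\delta_k)^{-1}$. The set
$$A_0=\{x\in[0,1]:\dist(x,q_k^{-1}\Z)\leq\delta_k\text{ for all }k\}$$
has dimension at least $s/2$, so $A=A_0\times A_0$ has dimension at least $s$.

Let $\Theta$ be the set of $\tau\in[0,1]$ that, for every $k$, lie within $\delta_k$ of a fraction with denominator $n\leq n_k$. For such $\tau$, the bounded set $L_\tau(A\times A)$ lies in the $O(\delta_k)$-neighbourhood of $(nq_k)^{-1}\Z^2$. Its area is therefore $O((nq_k\delta_k)^2)=O(k^{-2})$ for every $k$, and so $\mathcal L^2(A-g_\tau(A))=0$.

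The fractions with denominator at most $n_k$ are $n_k^{-2}$-separated, and $n_k^{-2}=k^2\delta_k^{2-s}$ is much larger than $\delta_k$. Farey fractions are equidistributed. So if $q_k$ is large enough, every subinterval of $[0,1]$ of length $\delta_{k-1}$ contains $\gtrsim\delta_{k-1}n_k^2$ of them. The bound above, with $m_k\approx\delta_{k-1}n_k^2$ and $\e_k\approx n_k^{-2}$, gives $\dim\Theta\geq2-s$.
\end{proof}

Apply this example with an exponent slightly larger than $\max\{s,t\}$. It shows that for $1<s,t<2$, no bound smaller than $2-\max\{s,t\}$ is possible in Theorem \ref{main}. Mattila asked in \cite[Section 7]{M5} whether one always has $\dim E\leq\max\{0,3-s-t\}$. The answer is therefore negative for all $1<s,t<2$. We do not know whether $2-s$ is the correct bound when $s=t$.

\section{Concluding remarks}

Mattila's conjecture in the plane is not completely settled here. When $\dim A+\dim B>2$ and $\dim B\leq1$, we need the additional hypothesis of Theorem \ref{general}. It enters only through Lemma \ref{spread}, but it cannot simply be dropped from the proof: if $B$ lies in a line, then all the intersections really are collinear. In higher dimensions the rigid motions taking $y$ to $x$ no longer form a curve, and we have no substitute for Lemma \ref{heavy}. A solution of the related distance set conjecture of Falconer was recently announced in \cite{O}. We do not use it.

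Several ideas in the proof have precedents. The orthogonality argument in Lemma \ref{collinear} is a relative of the high--low method of Guth, Solomon and Wang \cite{GSW}. Choosing scales from a Lipschitz branching function goes back to Keleti and Shmerkin \cite{KS}. In terms of lines in $\R^3$, the conclusion of Lemma \ref{collinear} is the planiness property of Katz, {\L}aba and Tao \cite{KLT}. Playing planiness against sum-product phenomena is the strategy of Katz and Tao that Wang and Zahl carried out for sticky Kakeya sets in \cite{WZs}. In our situation the union of the lines already has full dimension, and the contradiction comes from the product structure of $\mu\times\nu$.

\end{document}
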